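\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{thmH}{Theorem H}
\newtheorem*{thmZ}{Theorem Z}
\newtheorem*{thmBZ}{Theorem BZ}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\m}{m}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}

\title{Mahler's measure and the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Mahler measure of a two variable polynomial controls the
curve it defines, in a way that does not involve the degree. The basic
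inequality bounds the measure from below by the area of the Newton polygon
divided by minus the Euler characteristic of the normalized curve, and it is
sharp up to a constant. It follows that the Faltings height of a curve of genus
$g\ge1$ is at most $g(3\m(P)+\log g+4)$ for every integral plane model $P=0$.
Hence only finitely many curves of a given genus have a model of bounded
measure. We then prove Boyd's conjecture on limits of Mahler measures for curves
of bounded gonality, in particular for all rational, elliptic and hyperelliptic
curves: the polynomials of bounded measure that define such curves, translates
of subtori excepted, come from finitely many polynomials by monomial
substitution.
\end{abstract}

\maketitle

\section*{Introduction}

This paper asks what can be said of a curve $P(x,y)=0$ when all one knows is a
bound for the Mahler measure $\m(P)$. Our answer rests on the inequality
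\begin{equation}
\m(P)\ \ge\ \frac{3}{320}\cdot\frac{|\Delta|}{\chi}. \tag{a}
\end{equation}

Here $P$ is an absolutely irreducible Laurent polynomial with integer
coefficients whose Newton polygon $\Delta$ has area $|\Delta|>0$. The smooth
projective model $X$ of the curve has genus $g$, the set of zeros and poles of
$x$ and $y$ on $X$ is $S$, and $\chi=2g-2+\#S$. A generic polynomial has
$\chi=2|\Delta|$, and singularities make $\chi$ smaller. So (a) says that
singularities must be paid for in Mahler measure. The polynomials whose measures
have been related to dilogarithms and $L$-values, such as those of Boyd
\cite{Bo2} and of Boyd and Rodriguez-Villegas \cite{BRV}, mostly define curves of
small genus, and often very singular ones.

Three facts go into the proof of (a).

\medskip\noindent{\bf A.} The measure of $P$ is an intersection number on an
arithmetic surface. The Hodge index theorem therefore turns any test function on
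$X(\C)$ into a lower bound for it.

\medskip\noindent{\bf B.} Away from the torus $|x|=|y|=1$, the image of the curve
under $(\log|x|,\log|y|)$ runs along rays through the origin, up to a total error
bounded by the measure.

\medskip\noindent{\bf C.} The logarithmic Gauss map $(dx/x:dy/y)$ has degree at
most $\chi$. Its Dirichlet integral is thus $O(\chi)$, however complicated the
curve.

\medskip
These facts have separate histories. {\bf A} is due to Faltings \cite{Fa2} and
Hriljac \cite{Hr}, and test functions are used in this way on $\PP^1$ in
quantitative equidistribution \cite{FR}. {\bf B} comes from the convexity of the
Ronkin function, studied by Passare and Rullg{\aa}rd \cite{PR}. The map in
{\bf C} is a standard tool for amoebas \cite{Mi}. Our contribution is to use the
Gauss map as the test function.

A first consequence of (a) concerns the lattice width $w$ of $\Delta$, which is
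the least degree on $X$ of a non-constant monomial. We show that
\begin{equation}
\gon(X)\ \le\ w\ \le\ 1280\,\m(P)\gon(X), \tag{b}
\end{equation}
where the gonality $\gon(X)$ is the least degree of any non-constant function.
For nondegenerate polynomials the gonality equals $w$ apart from a few
exceptional polygons \cite{Ka,CC}. In (b) the singularities are arbitrary.

From (b) we deduce that for $g\ge1$ the stable Faltings height satisfies
\begin{equation}
h_F(X)\ \le\ g\,\bigl(3\m(P)+\log g+4\bigr). \tag{c}
\end{equation}
The earlier bounds of this kind that we know of depend on the degree of the model
or of a covering \cite{Re,Ja}. Since (c) does not, only finitely many curves of
genus $g$ occur, up to isomorphism over $\Qbar$, among all the polynomials of
measure at most $M$.

Our main application is to the range of Mahler's measure. Boyd \cite{Bo1}
conjectured that a limit of measures of integer polynomials is again the measure
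of an integer polynomial, possibly in more variables. This is known for
polynomials of bounded length (Smyth \cite{Sm}) or with a bounded number of terms
(Dobrowolski and Smyth \cite{DS}). We prove it for irreducible $P$ with
$|\Delta|>0$ whose curves have bounded gonality, with no assumption on the
coefficients. In fact, if $\m(P)$ and $\gon(X)$ are bounded, then after a monomial
change of variables
\begin{equation}
\Phi(x)\,P(x,y)=F(x^{k_1},\dots,x^{k_n},y), \tag{d}
\end{equation}
where $\Phi$ is a product of cyclotomic polynomials and $F$ belongs to a finite
list.

We prove (a), (b) and (c) for algebraic coefficients, with $\m(P)$ replaced by
the normalized height. Amoroso and David \cite{AD1,AD2} bounded this height from
below by a negative power of the logarithm of the degree. The weakest case of
(a), namely $\chi=2|\Delta|$, gives the constant $3/640$. All of our applications
need the dependence on $\chi$.

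Boyd's conjecture in full, Lehmer's problem in one variable and the analogue for
$K_3$ raised in \cite{BRV} are not settled here; see \S10.

\section{Polygons, curves and heights}

Let $P=\sum_{a\in\Z^2}c_a\,x^{a_1}y^{a_2}$ be a non-zero Laurent polynomial over a
number field $K$. We write $\m$ for the mean of $\log|\cdot|$ over the unit torus
and $\Av$ for the average over the embeddings $\sigma\colon K\to\C$. The
\emph{height} of $P$ is
\[
h(P)=\Av\,\m(P^\sigma)+\frac1{[K:\Q]}\sum_{\mathfrak p}\log\max_a|c_a|_{\mathfrak p},
\qquad |c|_{\mathfrak p}=N\mathfrak p^{-\ord_{\mathfrak p}c}.
\]
It does not depend on $K$ and is additive on products. It is unchanged by scaling,
Galois conjugation, translation by torsion points and monomial substitutions of
non-zero determinant. If the $c_a$ are coprime integers then $h(P)=\m(P)$.

Until the end of \S6 we assume that $P$ is absolutely irreducible and that
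$|\Delta|>0$. We keep the notation $X,g,S,\chi$ of the introduction and put
$Y=X\setminus S$.

No non-trivial monomial is constant on $X$, so the vectors $(\ord_px,\ord_py)$,
$p\in S$, span $\R^2$. Their sum is zero, whence $\#S\ge3$. By Baker's bound $g$
is at most the number of interior lattice points of $\Delta$, and $\#S$ is at
most the number of lattice points on its boundary. Pick's formula now gives
\begin{equation}\label{pick}
1\le\chi\le2|\Delta|.
\end{equation}

For $a\in\R^2$ set
\begin{equation}\label{deg}
\deg a=\max_{v,v'\in\Delta}\det(a,v-v')=\frac12\sum_e|\det(a,e)|,
\end{equation}
where $e$ runs over the edge vectors of $\Delta$. This is a norm. For $a\in\Z^2$
it is the degree of $x^{a_1}y^{a_2}$ on $X$, as one sees by reducing to
$a=(1,0)$. The lattice width $w$ is its least value on $\Z^2\setminus\{0\}$.

On each of the Riemann surfaces $Y^\sigma(\C)$ we have the proper map
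\[
u=(\log|x|,\log|y|)
\]
to $\R^2$. For every real $a\ne0$ the function $a\cdot u$ is harmonic and not
constant. We write
\[
\langle f,f'\rangle=\frac1{2\pi}\int_Y\nabla f\cdot\nabla f'\,dA
\]
for the Dirichlet pairing, which is the same in any conformal metric. For vector
valued functions we sum over the components.

\section{The height as an intersection number}

We may take $K$ totally imaginary. For $a\in\Z^2$ let $L_a$ be the pull-back by
$x^{a_1}y^{a_2}\colon X\to\PP^1$ of $\OO(1)$ with its canonical adelic metric, the
one whose Green function is $\log^+|z|_v$ at every place. We use the intersection
product of \cite{Zh2}, divided by $[K:\Q]$. Then
\begin{equation}\label{int}
L_a\cdot L_b=|\det(a,b)|\,h(P).
\end{equation}

For the standard basis, \eqref{int} is the usual formula for the canonical height
of a curve in $\PP^1\times\PP^1$ \cite{Mai,BPS}. Indeed, the triple products of the
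two canonical bundles vanish, and the product of their curvatures is Haar measure
on the unit torus, or the Gauss point at a finite place. For any independent
$a,b$, push the curve forward by the isogeny they define. The resulting cycle has
as its equation the norm of $P$, a product of $|\det(a,b)|$ torsion translates of
$P$, and the projection formula gives \eqref{int}. If $a,b$ are dependent, both
bundles come from multiples of the canonical bundle on a single $\PP^1$, whose
self-intersection is zero.

We need the Hodge index theorem \cite{Fa2,Hr} in the following form \cite{YZ}.

\begin{thmH}
An integrable adelic line bundle of degree zero on $X$ has non-positive
self-intersection.
\end{thmH}

Let $\varphi=(\varphi_\sigma)$ be a family of smooth real functions with compact
support in $Y^\sigma(\C)$, compatible with complex conjugation. Let
$\OO(\varphi)$ be the trivial bundle with $\|1\|_\sigma=e^{-\varphi_\sigma}$. On
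$Y$ the curvature of $L_a$ is $1/2\pi$ times the Laplacian of $\max(0,a\cdot u)$,
or equally of $\frac12|a\cdot u|$. Integration by parts gives
\[
L_a\cdot\OO(\varphi)=-\Av\langle\varphi,\tfrac12|a\cdot u|\rangle,
\qquad \OO(\varphi)^2=-\Av\langle\varphi,\varphi\rangle .
\]
Take finitely many vectors $a_i$ and numbers $\lambda_i$ with
$\sum\lambda_i\deg a_i=0$, and put $\psi=\frac12\sum\lambda_i|a_i\cdot u|$.
Applied to $\sum\lambda_iL_{a_i}+\OO(\varphi)$, Theorem H reads
\begin{equation}\label{hodge}
\Av\bigl(-2\langle\varphi,\psi\rangle-\langle\varphi,\varphi\rangle\bigr)
\le-h(P)\sum_{i,j}\lambda_i\lambda_j|\det(a_i,a_j)| .
\end{equation}

This holds at first for rational $\lambda_i$ and integral $a_i$, and then for
rational $a_i$ by homogeneity. By dominated convergence
$\langle\varphi,|a\cdot u|\rangle$ is continuous in $a$. Hence \eqref{hodge}
extends to real $\lambda_i,a_i$ and, through Riemann sums, to integrals over a
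continuous family of vectors. In each approximation we change one coefficient by
$o(1)$ to keep the degree zero. Finally, approximation in the Dirichlet norm
allows $\varphi$ to be merely Lipschitz.

We now choose coordinates. Among the Euclidean structures on the plane of
exponents that have the standard area, take one for which the perimeter $\ell$ of
$\Delta$ is least. It exists because $|\Delta|>0$. Until the end of \S4 we use
orthonormal coordinates for this structure and the dual coordinates $(u_1,u_2)$
for $u$. Thus $u_i=\operatorname{Re}z_i$, where $(z_1,z_2)$ is obtained from
$(\log x,\log y)$ by a matrix in $SL_2(\R)$. If $\theta_e$ is the argument of the
edge $e$, the vanishing of the first variation of $\ell$ says that
\begin{equation}\label{round}
\sum_e|e|\cos2\theta_e=\sum_e|e|\sin2\theta_e=0 .
\end{equation}

Write $u=(r\cos\alpha,r\sin\alpha)$. In \eqref{hodge} use the vectors
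$(\cos\beta,\sin\beta)$, $0\le\beta\le\pi$, with the weight $3\cos2\beta\,d\beta$.
We have
\[
\int_0^\pi\cos2\beta\,|\cos(\alpha-\beta)|\,d\beta=\tfrac23\cos2\alpha,\qquad
\int_0^\pi\cos2\beta\,|\sin(\alpha-\beta)|\,d\beta=-\tfrac23\cos2\alpha .
\]
The first formula gives $\psi=r\cos2\alpha$. The second, with \eqref{deg} and
\eqref{round}, shows that the degree is $-\sum|e|\cos2\theta_e=0$. It also shows
that the double sum in \eqref{hodge} becomes
$-6\int_0^\pi\cos^22\beta\,d\beta=-3\pi$. The weight $3\sin2\beta\,d\beta$ behaves
in the same way. Adding the two inequalities we get the form of {\bf A} that we
shall use.

\begin{proposition}\label{pA}
Let $\psi=r(\cos2\alpha,\sin2\alpha)$. For any family of compactly supported
Lipschitz maps $\varphi_\sigma\colon Y^\sigma(\C)\to\R^2$, compatible with complex
conjugation,
\[
\Av\bigl(-2\langle\varphi,\psi\rangle-\langle\varphi,\varphi\rangle\bigr)\le6\pi\,h(P).
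\]
\end{proposition}

\section{The Ronkin function}

Fix an embedding $\sigma$ and drop it from the notation. Give $Y$ the conformal
metric $|dz_1|^2+|dz_2|^2$, which degenerates at only finitely many points, and
let $\mu$ be its area measure divided by $2\pi$. Then
$|\nabla u_1|^2+|\nabla u_2|^2=1$. Off the null set $r=0$ we may therefore put
\[
c=|\nabla r|^2,\qquad 1-c=|r\nabla\alpha|^2 .
\]
The function $1-c$ vanishes where the image of $u$ moves along a ray through the
origin.

The \emph{Ronkin function} $N$ on $\R^2$ is the mean of $\log|P|$ over the fibers
of the map $u\colon(\C^*)^2\to\R^2$. It is convex \cite{PR}, and $N(0)=\m(P)$. Let
$f$ be smooth with compact support in $\R^2$, and apply the Poincar\'e--Lelong
formula to the form $f(u)\,\frac i2\,dz_1\wedge d\bar z_1$. The fibers have volume
$4\pi^2$, so we obtain
\[
\int_Yf(u)\,|\nabla u_1|^2\,d\mu=\int_{\R^2}N\,\frac{\partial^2f}{\partial u_2^2}\,du .
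\]
The same is true after any rotation of the coordinates. Hence $u$ carries the
matrix of measures $(\nabla u_i\cdot\nabla u_j)\,\mu$ to the cofactor matrix of
the Hessian of $N$. In polar coordinates this means that $c\,\mu$ goes to
$(N_r/r+N_{\alpha\alpha}/r^2)\,du$ and $(1-c)\mu$ goes to $N_{rr}\,du$, the
derivatives being taken as distributions on $r>0$. Put
\[
n(r)=\int_0^{2\pi}N(r\cos\alpha,r\sin\alpha)\,d\alpha ,
\]
a convex function of $r\ge0$. Integrating over $\alpha$ we find
\begin{equation}\label{polar}
\int_{r<\rho}c\,d\mu=n(\rho)-n(0),\qquad
\int_Y(1-c)\,d\mu=\int_{(0,\infty)}r\,dn'(r).
\end{equation}

Let $H(\alpha)$ be the support function of $\Delta$. For all but finitely many
$\alpha$ it is attained at a single vertex $v(\alpha)$. The measure of a
polynomial is at least the logarithm of the absolute value of any vertex
coefficient, by Jensen's formula. So $N-rH(\alpha)$ lies between
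$\log|c_{v(\alpha)}|$ and $\log\sum|c_a|$, and it tends to the first of these as
$r\to\infty$. By Cauchy's formula $\int H\,d\alpha=\ell$. Thus $n(r)-\ell r$ is
convex and bounded, and it decreases by a total of $2\pi\delta$, where
\[
\delta=\delta_\sigma=\m(P^\sigma)-\frac1{2\pi}\int_0^{2\pi}\log|\sigma c_{v(\alpha)}|\,d\alpha .
\]
In particular $n'$ increases to $\ell$ and
$\int r\,dn'=\int_0^\infty(\ell-n')\,dr=2\pi\delta$. The product formula for each
vertex coefficient gives $\Av\delta_\sigma\le h(P)$. Together with \eqref{polar}
this is the precise form of {\bf B}.

\begin{proposition}\label{pB}
There are numbers $\delta_\sigma\ge0$ with $\Av\delta_\sigma\le h(P)$ such that on
$Y^\sigma(\C)$, for every $\rho>0$,
\[
\int_{r<\rho}c\,d\mu\ge\rho\ell-2\pi\delta_\sigma,\qquad
\int(1-c)\,d\mu=2\pi\delta_\sigma .
\]
\end{proposition}

\section{The Gauss map as a test function}

The forms $dz_1,dz_2$ are sections of $\Omega^1_X(S)$, a line bundle of degree
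$\chi$. So the Gauss map $(dz_1:dz_2)\colon X(\C)\to\PP^1(\C)$ has degree at most
$\chi$. Identify $\PP^1(\C)$ with the unit sphere and keep two of the three
coordinates:
\[
p=\frac{\bigl(|dz_1|^2-|dz_2|^2,\ 2\operatorname{Re}(dz_1\,d\bar z_2)\bigr)}{|dz_1|^2+|dz_2|^2}
=\bigl(|\nabla u_1|^2-|\nabla u_2|^2,\ 2\,\nabla u_1\cdot\nabla u_2\bigr).
\]
This is a smooth map $X(\C)\to\R^2$, compatible with complex conjugation. The
squared gradient of a coordinate on the sphere has integral $8\pi/3$. By
conformal invariance,
\begin{equation}\label{gauss}
\langle p,p\rangle\le\tfrac83\,\chi .
\end{equation}

Let $q=(\cos2\alpha,\sin2\alpha)$, $q^\perp=(-\sin2\alpha,\cos2\alpha)$ and
$b=\nabla r\cdot r\nabla\alpha$. Rotating the coordinates through $\alpha$ shows
that
\[
p=(2c-1)\,q+2b\,q^\perp .
\]
As $b^2\le c(1-c)$, the vector $p$ is close to $q$ wherever $c$ is close to $1$.
Unlike $q$, however, it has controlled energy near $r=0$. This suggests
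flattening the cone $\psi=rq$ by means of
\[
\varphi=\max(\rho-r,0)\,p ,
\]
where $\rho>0$ will be chosen shortly. Since $u$ is proper, $\varphi$ is Lipschitz
with compact support in $Y$.

We have $\nabla\psi=q\otimes\nabla r+2q^\perp\otimes r\nabla\alpha$, so
$|\nabla\psi|^2=c+4(1-c)$. On $r<\rho$ we have
$\nabla(\psi+\varphi)=E+(\rho-r)\nabla p$, where
\[
E=\nabla\psi-p\otimes\nabla r
=2(1-c)\,q\otimes\nabla r+2\,q^\perp\otimes(r\nabla\alpha-b\nabla r).
\]
Therefore
\[
|E|^2=4c(1-c)^2+4\bigl(1-c-2b^2+b^2c\bigr)\le5(1-c),
\]
and $|\nabla(\psi+\varphi)|^2\le10(1-c)+2\rho^2|\nabla p|^2$. By
Proposition~\ref{pB} and \eqref{gauss},
\begin{align*}
-2\langle\varphi,\psi\rangle-\langle\varphi,\varphi\rangle
&=\int_{r<\rho}\bigl(|\nabla\psi|^2-|\nabla(\psi+\varphi)|^2\bigr)\,d\mu\\
&\ge\int_{r<\rho}\bigl(c-6(1-c)\bigr)\,d\mu-2\rho^2\langle p,p\rangle\\
&\ge\rho\ell-14\pi\delta_\sigma-\tfrac{16}3\,\rho^2\chi .
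\end{align*}
Take $\rho=3\ell/(32\chi)$ and average over $\sigma$. Proposition~\ref{pA} yields
\[
\frac{3\ell^2}{64\chi}\le20\pi\,h(P).
\]
The isoperimetric inequality $\ell^2\ge4\pi|\Delta|$ completes the proof of (a).

\begin{theorem}\label{t1}
Let $P\in\Qbar[x^{\pm1},y^{\pm1}]$ be irreducible, with $|\Delta|>0$. Then
\[
h(P)\ \ge\ \frac3{320}\cdot\frac{|\Delta|}{2g-2+\#S}.
\]
\end{theorem}

\section{Gonality and lattice width}

Let $w\le d$ be the successive minima of $\Z^2$ for the norm \eqref{deg}. Up to a
rotation, the unit ball of this norm is the polar body of $\Delta-\Delta$. Two
classical inequalities apply in the plane: $|\Delta-\Delta|\le6|\Delta|$, and the
areas of a symmetric convex body and of its polar have product at least $8$. The
ball thus has area at least $4/(3|\Delta|)$, and Minkowski's second theorem gives
\begin{equation}\label{mink}
wd\le3|\Delta|.
\end{equation}
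In the plane the successive minima are attained by a basis. After a monomial
change of variables we may therefore assume that $x$ has degree $w$ on $X$ and $y$
has degree $d$.

Let $f\in\Qbar(X)$ have degree $\gamma=\gon(X)$. For all but finitely many
$\lambda\in\Q$, the function $x+\lambda y$ generates $\Qbar(X)$ over $\Qbar(f)$.
Its degree is at most $w+d$. Castelnuovo's inequality gives
$g\le(\gamma-1)(w+d-1)$. Also $\#S\le2(w+d)$, so that
\[
\chi\le2\gamma(w+d)\le4\gamma d .
\]
When we insert this and \eqref{mink} in Theorem~\ref{t1}, the number $d$ cancels
and we are left with (b).

\begin{theorem}\label{t2}
Under the hypotheses of Theorem~\ref{t1},
\[
w\le1280\,h(P)\gon(X).
\]
\end{theorem}

\section{Mahler's measure and the Faltings height}

Suppose that $g\ge1$, and keep the coordinates of \S5. Multiplying by a monomial,
we may write $P=\sum_{i=0}^wa_i(x)y^i$ with polynomials $a_i$. Enlarge $K$ so that
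$X$ has semistable reduction and $P$ can be scaled to have coprime coefficients in
$\OO_K$. Then $h(P)=\Av\m(P^\sigma)$.

Let $\mathcal E$ be the module of global sections of the relative dualizing sheaf
of the minimal regular model, with the norms
$\|\omega\|_\sigma^2=\frac i2\int\omega\wedge\bar\omega$. By definition $h_F(X)$ is
the arithmetic degree of $\mathcal E$ divided by $[K:\Q]$. We shall show that no
$\omega\ne0$ in $\mathcal E$ is short.

Put $f=\omega/(dx/x)$, and let $R(x)$ be the norm of $f$ from $K(X)$ to $K(x)$. We
claim that
\begin{equation}\label{norm}
R\cdot\disc_yP\in\OO_K[x].
\end{equation}
It is enough to check this in the localization $A$ of $\OO_K[x]$ at a prime of
height one. Let $B$ be the integral closure of $A$ in $K(X)$. Blow up the minimal
model until $x$ becomes a morphism to $\PP^1_{\OO_K}$. The form $\omega$ remains a
section of the dualizing sheaf, and over $A$ the morphism is finite and given by
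$B$. Hence $\omega/dx$, and with it $f$, lies in the inverse different of $B/A$.
So $R$ lies in the inverse of the discriminant of $B/A$. On the other hand, the $w$
elements
\[
1,\quad a_wy,\quad a_wy^2+a_{w-1}y,\quad\dots,\quad a_wy^{w-1}+\dots+a_2y
\]
belong to $B$ and have discriminant $\disc_yP$. This proves \eqref{norm}.

Let $I_\sigma(s)$ be the mean of $\log|R^\sigma|$ on the circle $|x|=e^s$.
Mahler's inequality for the discriminant \cite{Mah}, integrated over $|x|=1$, gives
\[
\m(\disc_yP^\sigma)\le w\log w+(2w-2)\m(P^\sigma).
\]
A non-zero polynomial over $\OO_K$ has non-negative average measure. So
\eqref{norm} implies
\begin{equation}\label{I0}
\Av I_\sigma(0)\ge-w\log w-2w\,h(P).
\end{equation}
The poles of $R$ in $\C^*$ come from the ramification of $x$. By the
Riemann--Hurwitz formula there are at most $2g-2+2w$ of them, counted with
multiplicity. Jensen's formula then gives
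\begin{equation}\label{Is}
I_\sigma(s)+I_\sigma(-s)\ge2I_\sigma(0)-(2g-2+2w)|s| .
\end{equation}

Take $\rho=w/(g-1+w)$. In the metric $|dx/x|^2$, the part of $X^\sigma(\C)$ where
$e^{-\rho}<|x|<e^\rho$ has area $4\pi\rho w$, and $\|\omega\|_\sigma^2$ is at least
the integral of $|f|^2$ over it. By the concavity of the logarithm and \eqref{Is},
\[
\log\|\omega\|_\sigma^2\ge\log(4\pi\rho w)+\frac1{\rho w}\int_{-\rho}^{\rho}I_\sigma(s)\,ds
\ge\log(4\pi\rho w)+\frac2wI_\sigma(0)-1 .
\]
Averaging and using \eqref{I0}, we conclude that
\begin{equation}\label{short}
-\Av\log\|\omega\|_\sigma\le2h(P)+\tfrac12\log(g+w).
\end{equation}
The same holds over every finite extension of $K$.

To pass from vectors to the determinant we use the absolute Siegel lemma, a
consequence of Zhang's theorem on successive minima \cite{Zh1}; see \cite{GR}.

\begin{thmZ}
Let $\mathcal E$ be a hermitian vector bundle over $\OO_K$ of rank $g$ and
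normalized degree $D$, and let $\varepsilon>0$. Over some finite extension of $K$
it has a line subbundle of normalized degree at least
$D/g-\frac12\log g-\varepsilon$.
\end{thmZ}

Our $\mathcal E$ commutes with base change, and over a further extension the line
subbundle has a generator $\omega$. Its normalized degree is then the left side of
\eqref{short}. Hence
\[
h_F(X)\le g\bigl(2h(P)+\tfrac12\log g+\tfrac12\log(g+w)\bigr).
\]
The degree of the model enters only through $w$, and Theorem~\ref{t2} removes it.
Indeed $\gon(X)\le g+1\le2g$, so $w\le2560\,g\,h(P)$. Since
$\frac12\log(1+2560t)\le t+4$ for $t\ge0$, we arrive at (c). Faltings' finiteness
theorem for the height \cite{Fa1} and Torelli's theorem give the last assertion
below.

\begin{theorem}\label{t3}
Let $P\in\Qbar[x^{\pm1},y^{\pm1}]$ be irreducible and define a curve $X$ of genus
$g\ge1$. Then
\[
h_F(X)\le g\,\bigl(3h(P)+\log g+4\bigr).
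\]
In particular, for given $g$ and $M$, the absolutely irreducible integer
polynomials with $\m(P)\le M$ define only finitely many curves of genus $g$, up to
isomorphism over $\Qbar$.
\end{theorem}

\section{Short multiples}

Theorem~\ref{t2} bounds the degree of $P$ in one variable. We now deal with the
other variable. The \emph{length} of a Laurent polynomial is the sum of the
absolute values of its coefficients. We play the integrality of a leading
coefficient against an $L^2$ bound on the circle, an idea that goes back to Salem
\cite{Sa} and Cantor \cite{Ca}. We need it in a form that is uniform in the degree.

\begin{lemma}
For $0<\delta\le1$ there is a number $L(\delta)$ with the following property. Let
$F,G$ be functions on the unit circle with real Fourier coefficients and
$\|F\|_2^2+\|G\|_2^2\le1$. Then there are $U,V\in\Z[x^{\pm1}]$, not both zero and
of length at most $L(\delta)$, such that every Fourier coefficient of $UF+VG$ is
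less than $\delta$ in absolute value.
\end{lemma}

\begin{proof}
Put $H=1000\,\delta^{-3}$ and $\eta=\delta/(2H)$. For $\tau>0$ let $\Sigma(\tau)$
be the set of $n$ with $F_n^2+G_n^2>\tau^2$. It has $k\le\tau^{-2}$ elements. The
$i$-fold sumset of $\Sigma(\tau)\cup\{0\}$ has at most $(i+1)^k$ elements, so it
can grow by a factor greater than $3/2$ for only a bounded number of steps. Hence
there is a non-empty set $J\subset\Z$ with
\[
\#(J+\Sigma(\tau))\le\tfrac32\,\#J,\qquad\#J\le C(\tau),
\]
where $C(\tau)$ depends on $\tau$ alone.

Define $\tau_0=1$ and $\tau_{j+1}=\min\bigl(\tau_j/2,\ \delta/(8HC(\tau_j))\bigr)$.
The sets $\Sigma(\tau_{j+1})\setminus\Sigma(\tau_j)$ are disjoint. So for some
$j\le\eta^{-2}$ the sum of $F_n^2+G_n^2$ over this set is at most $\eta^2$. Fix such
a $j$, let $\Sigma=\Sigma(\tau_j)$, let $J$ be the corresponding set and put
$\nu=\#J$. Let $F',G'$ be the parts of $F,G$ with frequencies in
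$\Sigma(\tau_{j+1})$.

Consider the pairs $(U,V)$ of real Laurent polynomials supported on $J$. Let
$\mathcal B\subset\R^{2\nu}$ be the symmetric convex body on which the
coefficients of $U$ and $V$ are at most $H$, and those of $UF'+VG'$ at most
$\delta/2$, in absolute value. On $\mathcal B$ the discarded parts of $F$ and $G$
contribute at most $2H\nu\tau_{j+1}\le\delta/4$ to any coefficient of $UF+VG$. So
it suffices to find a non-zero lattice point in $\mathcal B$.

Give $U$ and $V$ independent centered Gaussian coefficients of variance $H^2$. The
$n$-th coefficient of $UF'+VG'$ then has variance $H^2v_n$, where
\[
v_n=\sum_{i\in J}\bigl(F_{n-i}'^{\,2}+G_{n-i}'^{\,2}\bigr)\le1,\qquad
\sum_{n\notin J+\Sigma}v_n\le\eta^2\nu .
\]
If $\xi$ is a centered Gaussian variable of variance $v>0$, comparison of a square
with its inscribed disc gives
\[
\operatorname{Prob}(|\xi|\le\lambda)^2\ge1-e^{-\lambda^2/2v}\ge(1+2v/\lambda^2)^{-1}.
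\]
By \v Sid\'ak's inequality \cite{Si}, the probability of finitely many events
$|\xi_i|\le\lambda_i$, for centered jointly Gaussian $\xi_i$, is at least the
product of their probabilities. Therefore
\[
\operatorname{Prob}(\mathcal B)\ge3^{-\nu}\prod_n\bigl(1+8H^2v_n/\delta^2\bigr)^{-1/2}
\ge3^{-\nu}(3H/\delta)^{-3\nu/2}e^{-\nu}.
\]
The Gaussian density is at most $(2\pi H^2)^{-\nu}$. It follows that
\[
\operatorname{vol}\mathcal B\ge\Bigl(\frac{2\pi\sqrt{1000}}{3^{5/2}\,e}\Bigr)^{\nu}>4^\nu ,
\]
and Minkowski's theorem provides the lattice point.
\end{proof}

Call $P=\sum_{i=0}^wa_i(x)y^i$, with $a_i\in\Z[x^{\pm1}]$, \emph{primitive} if the
$a_i$ have no common factor in $\Z[x^{\pm1}]$. Suppose that $P$ is primitive and
$\m(P)\le M$, and fix $k$ with $a_k\ne0$.

For $i\ne k$ the Fej\'er--Riesz theorem gives $W\in\R[x]$, without zeros in
$|x|<1$, such that $|W|^2=|a_k|^2+|a_i|^2$ on $|x|=1$. The length of a polynomial
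of degree at most $w$ is at most $2^w$ times the exponential of its measure.
Applying this to $P(x,\cdot)$ and integrating over $|x|=1$, we get
\[
\log|W(0)|=\m(W)\le M+w\log2 .
\]
Now use the lemma with $F=a_k/W$, $G=a_i/W$ and $\delta=2^{-w}e^{-M}$. These
rational functions have no poles in $0<|x|\le1$, so their Fourier series are their
Laurent series at $0$. If $Ua_k+Va_i$ were not zero, its lowest coefficient would
be a non-zero integer. The lowest coefficient of $UF+VG$ would then have absolute
value at least $1/|W(0)|\ge\delta$, which is excluded. Hence $Ua_k+Va_i=0$, and
$V\ne0$.

Thus $a_i/a_k=-U_i/V_i$, where $U_i,V_i$ have length at most $L(\delta)$. Put
$Q=a_k^{-1}\prod_{i\ne k}V_i$. Then $QP$ has integer coefficients and length at
most $(w+1)L(\delta)^w$. Since $P$ is primitive, $Q\in\Z[x^{\pm1}]$ by Gauss's
lemma. We have proved the following.

\begin{proposition}\label{pC}
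Every primitive $P\in\Z[x^{\pm1},y]$ with $\deg_yP\le w$ and $\m(P)\le M$ has a
multiple $Q(x)P(x,y)$, with $0\ne Q\in\Z[x^{\pm1}]$, whose length is bounded in
terms of $w$ and $M$.
\end{proposition}

\section{Boyd's conjecture for curves of bounded gonality}

It remains to make the factor $Q$ cyclotomic. For $k\in\Z^n$ write
$x^k=(x^{k_1},\dots,x^{k_n})$. We use a theorem of Bombieri and Zannier
(\cite[Appendix]{Sc}; see also \cite{BMZ}).

\begin{thmBZ}
Let $F_1,F_2\in\Q[t_1^{\pm1},\dots,t_n^{\pm1}]$ be coprime. There is a finite set
of non-zero vectors $b\in\Z^n$ with the following property. If
$F_1(\xi^k)=F_2(\xi^k)=0$, where $k\in\Z^n$ and $\xi\in\C^*$ is not a root of
unity, then $b\cdot k=0$ for one of these $b$.
\end{thmBZ}

We say that $P$ \emph{comes from} $F\in\Z[t_1^{\pm1},\dots,t_n^{\pm1},y]$ if
$\Phi(x)P(x,y)=F(x^k,y)$ for some $k\in\Z^n$, where $\Phi$ is a product of
cyclotomic polynomials, a sign and a power of $x$.

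Let $P_1,P_2,\dots$ be any sequence of polynomials as in Proposition~\ref{pC},
with $w$ and $M$ fixed. We claim that infinitely many of them come from a single
$F$.

Replace the power of $x$ in each term of a short multiple of $P_j$ by a new
variable. Only finitely many polynomials arise in this way. So along a
subsequence
\begin{equation}\label{fam}
F(x^{k^{(j)}},y)=Q_j(x)P_j(x,y),\qquad k^{(j)}\in\Z^n,\quad0\ne Q_j\in\Z[x^{\pm1}],
\end{equation}
with $F$ fixed. Among all subsequences and all representations \eqref{fam},
choose one with $n$ least. Then for each non-zero $b\in\Z^n$,
\begin{equation}\label{gen}
b\cdot k^{(j)}\ne0\quad\text{for all large }j .
\end{equation}
Otherwise infinitely many $k^{(j)}$ would lie in a lattice of rank $n-1$, and a
monomial substitution in $F$ would lower $n$.

Write $F=\sum F_i(t)y^i$ and divide by the greatest common divisor of the $F_i$.
As the $P_j$ are primitive, this preserves the form \eqref{fam}. Now a non-zero
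$F_i$ and a suitable integer combination of the $F_i$ are coprime over $\Q$, and
both vanish at $\xi^{k^{(j)}}$ for every non-zero root $\xi$ of $Q_j$. By
Theorem BZ and \eqref{gen}, these roots are roots of unity once $j$ is large. By
\eqref{gen} again, distinct monomials of $F$ stay distinct under the substitution
for large $j$, so the coefficients of $Q_j$ are coprime. Hence $Q_j$ has the form
required of $\Phi$, and the claim follows.

There are only countably many $F$. If no finite number of them accounted for all
the polynomials of Proposition~\ref{pC}, we could choose $P_j$ coming from none of
the first $j$. This would contradict the claim.

Finally, let $P$ be irreducible in $\Z[x^{\pm1},y^{\pm1}]$ with $|\Delta|>0$. Over
$\Qbar$ it is, up to a unit, a product of $\kappa$ conjugate factors. Each has
height $\m(P)/\kappa$ and lattice width $w/\kappa$. They all have the same
gonality $\gamma$, which we call the gonality of $P$. Theorem~\ref{t2} gives
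$w\le1280\,\gamma\m(P)$. After a substitution from $GL_2(\Z)$ and multiplication
by a monomial, $P$ is a polynomial of degree $w\ge1$ in $y$. It is primitive
because it is irreducible. This establishes (d).

\begin{theorem}\label{t4}
For each $\gamma$ and $M$ there is a finite set $\mathcal F$ of integer Laurent
polynomials with the following property. Let $P\in\Z[x^{\pm1},y^{\pm1}]$ be
irreducible, with $|\Delta|>0$, gonality at most $\gamma$ and $\m(P)\le M$. Then,
after a substitution from $GL_2(\Z)$ and multiplication by a monomial, $P$ comes
from a member of $\mathcal F$.
\end{theorem}

Smyth \cite[Theorem 1]{Sm} showed that for a fixed $F$ the measures of all the
non-zero polynomials obtained from $F$ by monomial substitutions, in any number of
variables, form a closed set $\mathcal M(F)$. Since $\m(\Phi)=0$, the measures in
Theorem~\ref{t4} lie in a finite union of such sets. A convergent sequence is
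bounded, so we obtain the case of Boyd's conjecture announced in the introduction.

\begin{theorem}\label{t5}
Let $P_1,P_2,\dots$ be irreducible integer Laurent polynomials in two variables,
with Newton polygons of positive area and bounded gonality; for instance, of
bounded genus. If $\m(P_j)$ converges, then its limit is the Mahler measure of a
polynomial with integer coefficients.
\end{theorem}

\section{Examples}

\subsection*{Example 1 -- A family of rational curves}
Let $N>k\ge1$ be coprime and
\[
P=x^N-(1-y)^k .
\]
The curve is parametrized birationally by $x=t^k$, $y=1-t^N$. The set $S$ consists
of $0$, $\infty$ and the $N$-th roots of unity. So $\chi=N$, $|\Delta|=Nk/2$ and
$w=k$. Jensen's formula gives
\[
\m(P)=k\,\m(1+x+y)=(0.6461\ldots)\,\frac{|\Delta|}{\chi}=(0.3230\ldots)\,\frac{w}{\gon(X)}.
\]
Thus Theorems~\ref{t1} and \ref{t2} are sharp up to the constants, for arbitrarily
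large values of these ratios. The polynomials $1+x^N+y^N$, which have width $N$
and constant measure, show that the gonality cannot be dropped from
Theorem~\ref{t2}.

\subsection*{Example 2 -- Plane curves with small coefficients}
Let $P\in\Z[x,y]$ be absolutely irreducible of total degree $d$, contain the
monomials $1,x^d,y^d$, and have coefficients of absolute value at most $H$. Then
$|\Delta|=d^2/2$, $\#S\le3d$ and $\m(P)\le\log((d+1)H)$. By Theorem~\ref{t1},
\[
2g-2\ \ge\ \frac{3d^2}{640\log((d+1)H)}-3d .
\]
In particular, if the curve is rational then $(d+1)H\ge e^{d/640}$.

\subsection*{Example 3 -- The class $\cA(\Q)$}
This class, introduced in \cite{BRV}, consists of the minimal polynomials $A$ of
pairs of non-constant functions $x,y$ on a curve $X$, all defined over $\Q$, for
which
\begin{equation}\label{tri}
x\wedge y=\sum_jr_j\,f_j\wedge(1-f_j)\quad\text{in }\textstyle\bigwedge^2(\C(X)^*)\otimes\Q .
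\end{equation}
They are normalized to have vertex coefficients $\pm1$. It is observed in
\cite[\S8]{BRV} that all the examples given there have integer coefficients. We
check that this always holds, so that $h(A)=\m(A)$ and our theorems apply to every
member of the class with $|\Delta|>0$. For $A$-polynomials of knots the
corresponding fact is due to Cooper and Long \cite{CL}.

Extend a $p$-adic valuation $v$ to an algebraically closed field $\Omega$ with
value group $\R$. Let $c_a$ be the coefficients of $A$, and consider the piecewise
affine function $T(u)=\min_a(v(c_a)+a\cdot u)$. Suppose that $T(0)<0$. The affine
pieces at the origin then have negative constant term, while those belonging to
the vertices of $\Delta$ have constant term $0$. So two adjacent pieces have
different constant terms, and their common edge lies on a line that misses the
origin. This edge contains a point whose coordinates are linearly independent over
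$\Q$.

By Kapranov's theorem \cite{EKL}, that point is $(v(x_0),v(y_0))$ for some zero
$(x_0,y_0)\in(\Omega^*)^2$ of $A$. One of the two valuations is irrational, so the
zero is not algebraic and $\Q(x,y)\cong\Q(x_0,y_0)$. Extend the resulting valuation
to $\C(X)$, with value group $\Gamma$. For any $f\ne0,1$, either $v(f)=v(1-f)$ or
one of the two is zero. Hence \eqref{tri} gives $v(x)\wedge v(y)=0$ in
$\bigwedge^2(\Gamma\otimes\Q)$, a contradiction. So $T(0)\ge0$ for every $p$, and
$A$ has integer coefficients.

By \cite[Theorem 1]{BRV}, $2\pi\m(A)$ is an explicit combination of Bloch--Wigner
dilogarithms of algebraic numbers. By Theorem~\ref{t3}, a bound for this
combination and for the genus leaves only finitely many possibilities for the
curve $A=0$, up to birational equivalence over $\Qbar$.

\section{Final remarks}

1) The hypothesis $|\Delta|>0$ is essential to the method. If $\Delta$ is a
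segment, the curve is a union of translates of a subtorus and the Gauss map is
constant. This is the case of Lehmer's problem in one variable, about which we
prove nothing.

2) We have not proved Boyd's conjecture for curves of unbounded gonality. By
Theorem~\ref{t1} and \eqref{pick}, a polynomial of bounded measure has $\chi$
comparable to $|\Delta|$. The argument of \S7 would need a second integer
polynomial $Q$, prime to $P$, with $\int\log\max(|P|,|Q|)$ bounded. We do not know
how to find one when the width is large.

3) The constants are not optimized. Example 4(c) of \cite{BRV} has $|\Delta|=3$,
$\chi=6$ and measure $0.2274\ldots$, so the best constant in (a) lies between
$3/320$ and $0.455$.

4) If $A\in\cA(\Q)$ satisfies $\pi\m(A)=rV_F$ as in \cite{BRV}, then (a) bounds $r$
from below. It does not bound the denominator of $r$, and so it does not answer
the question about $K_3$ asked there.

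\end{document}
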